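\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\U{{\mathbb U}}
\def\E{{\mathbb E}}
\def\D{{\mathcal D}}
\def\Ex{{\mathcal E}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Decouplings without $\epsilon$-loss]{Decouplings without $\epsilon$-loss for hypersurfaces with nonzero Gaussian curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the $\epsilon$-loss from the $l^p$ decoupling theorem of Bourgain and Demeter, for every compact $C^2$ hypersurface in $\R^n$ with nonzero Gaussian curvature and every $p>\frac{2(n+1)}{n-1}$.

When the second fundamental form is definite we also treat the remaining exponents, in all dimensions. There is no loss below the critical index. At the critical index we prove a weak type estimate with no loss, and a strong type estimate with loss $(\log\frac1\delta)^{1/p}$. This loss is attained by the paraboloid.
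\end{abstract}
\maketitle

\section{Statements of results}

Fix $n\ge2$ and a compact $C^2$ hypersurface $S\subset\R^n$ whose Gaussian curvature vanishes nowhere. For $0<\delta\le\frac12$, cover its $\delta$ neighborhood $\mathcal N_\delta$ by a boundedly overlapping family of boxes $\theta\subset\mathcal N_{C\delta}$ with $n-1$ sides $\sim\delta^{1/2}$ and one side $\sim\delta$. Throughout this section $\widehat f$ is supported in $\mathcal N_\delta$, and $\widehat{f_\theta}=1_\theta\widehat f$. The critical index is
$$p_n=\frac{2(n+1)}{n-1}.$$
Implicit constants may depend on $S$, on the constants of the cover, on the exponents and on $\epsilon$, but never on $\delta$.

Bourgain and Demeter \cite[Theorem 1.1]{BD2} proved that for $p\ge p_n$ and $\epsilon>0$
\begin{equation}\label{BD}
\|f\|_p\lesssim\delta^{\frac np-\frac{n-1}2-\epsilon}\Big(\sum_\theta\|f_\theta\|_p^p\Big)^{1/p}.
\end{equation}
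Our first theorem gives the exact order of the constant away from the endpoint, under the same hypotheses.

\begin{theorem}\label{t1}
For $p>p_n$ we have
$$\|f\|_p\lesssim\delta^{\frac np-\frac{n-1}2}\Big(\sum_\theta\|f_\theta\|_p^p\Big)^{1/p}.$$
\end{theorem}

This is false in general when $p=p_n$. For convex hypersurfaces we find what replaces it.

\begin{theorem}\label{t2}
Assume that the second fundamental form of $S$ is definite. Then for $p=p_n$
\begin{equation}\label{weak}
\sup_{\alpha>0}\alpha^p|\{|f|>\alpha\}|\lesssim\delta^{-1}\sum_\theta\|f_\theta\|_p^p,
\end{equation}
\begin{equation}\label{strong}
\|f\|_p\lesssim\Big(\log\frac1\delta\Big)^{1/p}\delta^{\frac np-\frac{n-1}2}\Big(\sum_\theta\|f_\theta\|_p^p\Big)^{1/p},
\end{equation}
while for $2\le p<p_n$
\begin{equation}\label{sub}
\|f\|_p\lesssim\delta^{-\frac{n-1}2(\frac12-\frac1p)}\Big(\sum_\theta\|f_\theta\|_p^p\Big)^{1/p}.
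\end{equation}
\end{theorem}

All the powers of $\delta$ are optimal, and so is the power of the logarithm in the case of the paraboloid; see Section \ref{s:last}. The proof of Theorem \ref{t1} applies equally to the $l^2$ decouplings of \cite{BD1} and \cite[Theorem 1.2]{BD2}.

\begin{theorem}\label{t3}
Assume that at each point of $S$ the smaller of the numbers of positive and of negative principal curvatures is $m$. Then for $p>\frac{2(n+1-m)}{n-1-m}$
$$\|f\|_p\lesssim\delta^{-\frac{n-1}4+\frac{n+1}{2p}}\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}.$$
\end{theorem}

The closest earlier results concern the parabola. Guth, Maldague and Wang \cite{GMW} reduced the loss at $p=6$ to a power of $\log\frac1\delta$. Deng, Fan, Guo, Guo and Luo \cite{DFGGL} and Li and Yung \cite{LY} obtained the sharp power $\frac16$ for discrete restriction, by non-archimedean methods. Du \cite{Du} then proved a restricted weak type estimate for the real parabola, and deduced $l^2$ decoupling with no loss for $p<6$ and with loss $\log\frac1\delta$ for $p=6$. In particular \eqref{sub} is known for the parabola. For $n\ge3$ we know of no earlier decoupling at $p_n$ with even a polylogarithmic loss; the $l^2$ form of this problem is recorded in \cite{BCLP}.

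Let $Q$ be a nondegenerate real quadratic form on $\R^{n-1}$, let $e(a)=e^{2\pi ia}$ and $N\ge2$, and put
$$u(x,t)=\sum_{j\in\Z^{n-1}\cap[-N,N]^{n-1}}a_je(j\cdot x+Q(j)t).$$
We apply our theorems with $\delta=N^{-2}$ to $u(x/N,t/N^2)$, multiplied by a band limited bump adapted to a ball of radius $N^2$. Periodicity in $x$ gives the following.

\begin{corollary}\label{cor}
With $m$ associated with the graph of $Q$ and $p>\frac{2(n+1-m)}{n-1-m}$,
$$\|u\|_{L^p([0,1]^n)}\lesssim N^{\frac{n-1}2-\frac{n+1}p}\|a\|_{l^2}.$$
If $Q$ is definite, then $\|u\|_{L^{p_n}([0,1]^n)}\lesssim(N^2\log N)^{1/p_n}\|a\|_{l^{p_n}}$.
\end{corollary}

The first estimate was suggested after \cite[Corollary 1.3]{BD2}. Major arc arguments give it for elliptic forms \cite{B2,BD1,KV} and for some hyperbolic ones, see \cite{LZ}. For coefficients of constant modulus, the second is the endpoint Strichartz estimate conjectured in \cite{DFGGL}. For arbitrary coefficients that conjecture is known on the square tori of dimension one \cite{DFGGL,LY} and two \cite{HK}.

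We do not improve \eqref{BD} at $p=p_n$ when $S$ is hyperbolic, and we do not prove the $l^2$ version of Theorem \ref{t2}.

\medskip

The decouplings of \cite{BD2} for quadrics are the only deep input. The main step, in Section \ref{s:super}, concerns the set where a sum of wave packets is within a factor $\mu$ of its largest possible size. We show that only $O_\epsilon(\log\mu)$ dyadic scales need to be decoupled there, so that $\delta^{-\epsilon}$ becomes $\mu^\epsilon$. In Section \ref{s:crit} we choose the scale according to the level, and turn $\mu^\epsilon$ into a gain $\mu^{-c}$.

We use several known ideas: the high-low method \cite{GSW,GMW}, Tao's sparse families of balls \cite{T}, refined decoupling \cite{GIOW}, Bourgain's localization of extension estimates \cite{B1} and Wolff's two-ends argument \cite{W}. A Littlewood--Paley decomposition of $|f|^2$ and the absorption of a weak type constant also appear, for the parabola, in \cite{DFGGL}.

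\section{Rescaling and wave packets}

Write $d=n-1$ and $z=(x,t)\in\R^d\times\R$. All scales are powers of $2$, and an $R$-cube is a dyadic cube in $\R^n$ with side $R$. A set is \emph{separated} if it is finite and $1$-separated. To bound the measure of a set it suffices to bound the cardinality of its separated subsets. The spectrum of a function is the support of its Fourier transform.

\subsection{Normalization}
By zooming in and cutting off a Taylor remainder, we cover $S$ by finitely many affine images of graphs over $[0,1]^d$ of functions $\phi_0\in C^2(\R^d)$, whose Hessians are uniformly continuous and within $\frac1{10}$ of a diagonal matrix with entries $\pm1$. Fix such a $\phi_0$. A \emph{phase} is any of the functions
$$\phi(\zeta)=s^{-2}\big(\phi_0(\xi+s\zeta)-\phi_0(\xi)-s\zeta\cdot\nabla\phi_0(\xi)\big),\qquad\xi\in\R^d,\ 0<s\le1.$$
All our estimates will be uniform over phases. Note that $\nabla\phi$ is bi-Lipschitz. Put $\Phi(\xi)=(\xi,\phi(\xi))$.

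Let $\D_s$ be the partition of $[0,1)^d$ into cubes $\tau=\xi_\tau+[0,s)^d$, and let $\E_\tau$ denote the average over $\D_s$. Define
$$v_\tau=\nabla\phi(\xi_\tau),\qquad A_\tau(x,t)=(s(x+tv_\tau),s^2t),$$
so that $\det A_\tau=s^{d+2}$. A \emph{$\tau$-wave} is a function
$$F_\tau(z)=e(z\cdot\Phi(\xi_\tau))\widetilde F_\tau(A_\tau z),$$
where $\widetilde F_\tau$ is bounded and has spectrum in a fixed ball $B(0,B_0)$. A \emph{sum at scale $s$} is an average $F=\E_\tau F_\tau$ of given $\tau$-waves, and we set
$$[F]_{q,p}=\big(\E_\tau\|\widetilde F_\tau\|_p^q\big)^{1/q}.$$
Constants may depend on $B_0$, which we will enlarge a bounded number of times. For example, multiplication by a bounded function with spectrum in $B(0,Cs^2)$ preserves $\tau$-waves.

For $r\ge s$ and $\sigma\in\D_r$, let $F_\sigma$ be the average of the $F_\tau$ with $\tau\subset\sigma$. This is a $\sigma$-wave, so $F$ is also a sum at scale $r$. Moreover, $\widetilde F_\sigma$ is a sum at scale $s/r$ for another phase, built from the same functions $\widetilde F_\tau$. This is parabolic rescaling.

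Each $\theta$ meets $O(1)$ others, and Fourier restriction to a box is bounded on $L^p$ for $1<p<\infty$. We may thus split $f$ into pieces with spectra in the boxes $\theta$ and with norms $O(\|f_\theta\|_p)$. After grouping them, $f$ consists, up to affine maps in frequency, of $O(1)$ sums $F$ at a scale $s\sim\delta^{1/2}$, with
\begin{equation}\label{dict}
[F]_{q,p}\lesssim s^{-d+\frac dq+\frac{d+2}p}\Big(\sum_\theta\|f_\theta\|_p^q\Big)^{1/q}.
\end{equation}
So Theorems \ref{t1} and \ref{t3} follow from $\|F\|_p\lesssim[F]_{q,p}$, with $q=p$ and $q=2$ respectively. We say that $D(q,p)$ holds if
$$\|F\|_p\lesssim s^{-\epsilon}[F]_{q,p}$$
for all $\epsilon>0$, all phases and all sums at scale $s$.

\begin{lemma}[Bourgain--Demeter]\label{l:BD}
$D(p_n,p_n)$ and $D\big(2,\frac{2(n+1-m)}{n-1-m}\big)$ hold.
\end{lemma}
\begin{proof}
For quadratic phases these are Theorems 1.1 and 1.2 of \cite{BD2}, after a linear change of variables and a splitting of $\D_s$ into $O(1)$ sparse families. In general, fix a large $K$. If $\sigma\in\D_r$ with $r\le r(K)$, the rescaled phase on $\sigma$ is within $K^{-2}$ of a quadratic one in $C^2([0,1]^d)$. Hence passing from scale $r$ to scale $r/K$ costs $C_\epsilon K^\epsilon$. The triangle inequality reaches scale $r(K)$, and handles an incomplete last step, at a cost $O_K(1)$. Iterate, with $K$ so large that $C_\epsilon\le K^\epsilon$.
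\end{proof}

\subsection{Wave packets}
Fix an even Schwartz function $\eta\ge0$ with integral $1$ and spectrum in $B(0,\frac12)$, so that $\sum_{k\in\Z^n}\eta(\cdot-k)=1$. The weight $w=\eta*(1+|\cdot|)^{-10n}$ is band limited and comparable to $(1+|\cdot|)^{-10n}$. Fix also a band limited Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[0,1]^n$, and let $\psi_Q$ be its translated dilate adapted to a cube $Q$.

For $u$ with spectrum in $B(0,C)$ put $u^*(y)=\sup_{y'}|u(y')|w(y-y')$. Convolution with a reproducing kernel and the inequality $w(y)w(y')\lesssim w(y+y')$ give
\begin{equation}\label{peetre}
(u^*)^p\lesssim|u|^p*w^p,\qquad1\le p<\infty.
\end{equation}
Also, $u^*$ is essentially constant on unit balls. Thus for separated $Y$ and $1<p<\infty$
\begin{equation}\label{sample}
\sum_{y\in Y}u^*(y)^p\lesssim\|u\|_p^p,\qquad\lambda^p\#\{y\in Y:u^*(y)>\lambda\}\lesssim\|u\|_{L^{p,\infty}}^p.
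\end{equation}
For a sum $F$ at scale $s$, orthogonality in $x$ and Bernstein's inequality give $\|F\|_2^2\lesssim s^{-2}[F]_{2,2}^2$ and $\sup_t\|F(\cdot,t)\|_2\lesssim[F]_{2,2}$. So for each interval $I$ and each separated $Y\subset\R^d\times I$
\begin{equation}\label{L2}
\sum_{y\in Y}F^*(y)^2\lesssim\min(s^{-2},1+|I|)\,[F]_{2,2}^2.
\end{equation}

A \emph{tube} over $\tau\in\D_s$ is a pair $T=(\tau,k)$ with $k\in\Z^n$. We write $w_T(z)=w(A_\tau z-k)$ and $\lambda T=\{z:|A_\tau z-k|\le\lambda\}$. A \emph{packet sum} at scale $s$ is a function
$$F=F_\T=s^d\sum_{T\in\T}F_T,$$
where $\T$ is a set of tubes, $F_T$ is a $\tau$-wave, and $|F_T|\le C_Mw_T^M$ for all $M\ge1$. Implicit constants may depend on the fixed sequence $C_M$. Define
$$|\T|=s^d\#\T,\qquad G=G_\T=s^d\sum_{T\in\T}w_T.$$
Roughly, $G(z)$ is the proportion of directions that are present at $z$. Clearly
\begin{equation}\label{basic}
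|F|\lesssim G\lesssim1,\qquad[F]_{p,p}^p\lesssim|\T|,\qquad G(z+y)\lesssim(1+s|y|)^{10n}G(z).
\end{equation}
For $\sigma\in\D_r$, the function $\widetilde F_\sigma$ is a packet sum at scale $s/r$ with the same constants $B_0,C_M$. We denote its tubes by $\T_\sigma$, and put $\widetilde G_\sigma=G_{\T_\sigma}$ and $G_\sigma=\widetilde G_\sigma\circ A_\sigma$. Then $\E_\sigma|\T_\sigma|=|\T|$ and $\E_\sigma G_\sigma=G$.

Any sum $F$ at scale $s$ decomposes into the packets $F_T=F_\tau\,\eta(A_\tau\cdot-k)$. We call $a_T=\widetilde F_\tau^*(k)$ the \emph{height} of $F_T$. If $a_T\le a$ on $\T$, then $a^{-1}F_\T$ is a packet sum. For each $\T$ and $\tau$, the $\tau$-wave of $F_\T$ satisfies
\begin{equation}\label{heights}
\|\widetilde F_{\T,\tau}\|_p^p\lesssim\sum_{T\in\T\text{ over }\tau}a_T^p\lesssim\|\widetilde F_\tau\|_p^p.
\end{equation}

\subsection{Two elementary lemmas}
Write frequencies as $(\zeta,\omega)\in\R^d\times\R$. Let $P_\rho$ be the multiplier $\chi(\zeta/\rho)$, where $\chi$ is smooth, equals $1$ on $B(0,1)$ and vanishes off $B(0,2)$. Two points of $\Z^n$ are \emph{$L$-neighbors} if they have the same last coordinate and their distance is at most $L$. We use the same word for the corresponding tubes over a common $\tau$.

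\begin{lemma}\label{l:high}
(a) Assume that $u_\tau$, $\tau\in\D_s$, has spectrum in $A_\tau^tB(0,C)$. Then for $\rho\le s$
$$\int_{|\zeta|\ge\rho}|\E_\tau\widehat{u_\tau}|^2\lesssim\frac{s^2}\rho\,\E_\tau\|u_\tau\|_2^2.$$

(b) Let $L\ge1$, and assume that each tube of a family $\T$ at scale $s$ has at most $\kappa L^d$ $L$-neighbors in $\T$. Then, for a suitable constant $C$, the set $\{G_\T>C\kappa\}$ meets $O(L\kappa^{-2}|\T|)$ of the $s^{-1}$-cubes.
\end{lemma}
\begin{proof}
(a) On the spectrum of $u_\tau$ we have $|\omega-\zeta\cdot v_\tau|\lesssim s^2$. For fixed $(\zeta,\omega)$ with $|\zeta|\ge\rho$ this confines $v_\tau$ to a slab of width $O(s^2/\rho)$. So it holds for a proportion $O(s^2/\rho)$ of the $\tau$. Apply Cauchy--Schwarz.

(b) We have $|P_{1/L}w(x,t)|\lesssim L^{-d}(1+|x|/L)^{-n}(1+|t|)^{-2}$. The hypothesis therefore gives $|P_{s/L}G|\lesssim\kappa$. By (a), $\|G-P_{s/L}G\|_2^2\lesssim Ls^{-n}|\T|$. This difference has spectrum in $B(0,Cs)$, and a dilate of \eqref{sample} finishes the proof.
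\end{proof}

\begin{lemma}\label{l:cluster}
Let $R_0\le\dots\le R_J$, and let $X$ be a finite set with at most $N$ points in each $R_J$-cube. There are $j<J$ and a family of $R_j$-cubes, with mutual distances at least $R_{j+1}$, which together contain at least $2^{-n}J^{-1}N^{-1/J}\#X$ points of $X$.
\end{lemma}
\begin{proof}
Let $Q_j(z)$ be the $R_j$-cube containing $z$. For each $z\in X$ there is $j<J$ with $\#(X\cap Q_{j+1}(z))\le N^{1/J}\#(X\cap Q_j(z))$. Some $j$ works for at least $\#X/J$ points. In each $R_{j+1}$-cube containing such a point $z$, keep one cube $Q_j(z)$. Finally, color the $R_{j+1}$-cubes by the parities of their coordinates and keep the best color.
\end{proof}

\section{Decouplings above the critical index}\label{s:super}

In this section we assume $D(q,p)$ for some $2\le q\le p<\infty$, and prove that
\begin{equation}\label{removal}
\|F\|_{p_2}\lesssim[F]_{q,p_2},\qquad p<p_2<\infty.
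\end{equation}
By Lemma \ref{l:BD}, and since $[F]_{q,p}$ increases with $q$, this implies Theorems \ref{t1} and \ref{t3}.

\subsection{Extension estimates}
Let $\Ex g(z)=\int_{[0,1]^d}g(\xi)e(z\cdot\Phi(\xi))\,d\xi$. For smooth $S$ and our values of $p$, the next lemma follows from the Stein--Tomas theorem. We adapt the argument of \cite{T} in order to cover $C^2$ phases. We need the bound
\begin{equation}\label{decay}
|\Ex1_\tau(z)|\lesssim|z|^{-1/6},
\end{equation}
valid for all dyadic cubes $\tau$. To prove it, we may assume that $|z|$ is large and that the side of $\tau$ exceeds $|z|^{-2/3}$. Split $\tau$ into cubes of side $\sim|z|^{-2/3}$ and linearize the phase on each, with error $O(|z|^{-1/3})$. If $|x+t\nabla\phi|\ge|z|^{5/6}$ at the center of a cube, the average of the linearized exponential is $O(|z|^{-1/6})$. The other cubes occur only if $|t|\sim|z|$, and their total measure is $O(|z|^{-d/6})$.

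\begin{lemma}\label{l:ext}
For $p_1>p$ we have $\|\Ex g\|_{p_1}\lesssim\|g\|_q$.
\end{lemma}
\begin{proof}
Let $\|g\|_q=1$, so that $|\Ex g|\le1$. Let $|\Ex g|\ge\alpha$ on a separated set of $N$ points. It suffices to show that $\alpha^pN^{1-2/J}\lesssim_J1$ for each $J$.

Apply Lemma \ref{l:cluster} with $R_0\sim N$ a power of $4$ and $R_{j+1}=R_j^{10n}$. We obtain at most $N$ cubes $Q_i$ of side $R$, with $N\lesssim R\lesssim N^{C(J)}$, which are $R^{10n}$-separated and contain $\gtrsim N^{1-1/J}$ of the points. Put $\Psi=\sum_i\psi_{Q_i}\lesssim1$ and $s=R^{-1/2}$.

For $\tau\in\D_s$, the operators $U_ig=\psi_{Q_i}^{1/2}\Ex(g1_\tau)$ have $L^2$ norm $O(R^{1/2})$, by Plancherel's identity in $x$. By \eqref{decay}, the Hilbert--Schmidt norm of $U_iU_{i'}^*$ is $O(R^{n-10n/6})=O(1)$ when $i\ne i'$. Schur's test gives
$$\|\Psi\,\Ex(g1_\tau)\|_2^2\lesssim\sum_i\|U_ig\|_2^2\lesssim R\|g1_\tau\|_2^2.$$
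Now $F=\Psi\,\Ex g$ is a sum at scale $s$, with $F_\tau=s^{-d}\Psi\,\Ex(g1_\tau)$, and
$$\|\widetilde F_\tau\|_p\lesssim\|\widetilde F_\tau\|_2\lesssim s^{-d/2}\|g1_\tau\|_2.$$
Hence $[F]_{q,p}\lesssim1$, and $D(q,p)$ gives $\alpha^pN^{1-1/J}\lesssim R^\epsilon$. Choose $\epsilon$ small in terms of $J$.
\end{proof}

\begin{lemma}\label{l:local}
Assume that $\Ex:L^{q_1}\to L^{p_1}$ is bounded, uniformly over phases, where $q_1\le\infty$. Let $F$ be a sum at scale $r$, let $Q$ be an $r^{-1}$-cube and let $z_0\in Q$. Then for separated $X\subset Q$
$$\sum_{z\in X}|F(z)|^{p_1}\lesssim\big(\E_{\sigma\in\D_r}\widetilde F_\sigma^*(A_\sigma z_0)^{q_1}\big)^{p_1/q_1},$$
with the usual interpretation if $q_1=\infty$.
\end{lemma}
\begin{proof}
The Fourier transform of $r^d\psi_QF_\sigma$ is supported in $B(\Phi(\xi_\sigma),Cr)$, and is $O(r^{-1}\widetilde F_\sigma^*(A_\sigma z_0))$. Foliate the spectrum of $\psi_QF$ by the graphs of $\phi+u$, $|u|\lesssim r$. The hypothesis applies on each graph, after covering its base by $O(1)$ unit cubes. Integrate in $u$ and use \eqref{sample}.
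\end{proof}

\subsection{Large values of packet sums}
In this subsection $F=F_\T$ is a packet sum at scale $s$, $\mu\ge1$, and $X$ is a separated set on which $|F|\ge1/\mu$. We may always assume that $\mu$ exceeds a large constant. The last two lemmas show that
\begin{equation}\label{percube}
\#(X\cap Q)\lesssim\mu^{p+1}\quad\text{for each $s^{-1}$-cube }Q.
\end{equation}
We begin with an estimate that is wasteful in $\mu$ but loses nothing in $s$.

\begin{lemma}\label{l:crude}
We have $\#X\lesssim\mu^{C_0}|\T|$, with $C_0=C_0(n,p)$.
\end{lemma}
\begin{proof}
Let $L\sim C\mu^2$ with $C$ large, and let $r=Ls$. If $r>1$, use \eqref{L2}. Otherwise let $H=\E_{\sigma\in\D_r}|F_\sigma|^2$, so that $H\ge\mu^{-2}$ on $X$. Since $P_s(F_\tau\overline{F_{\tau'}})=0$ unless $\dist(\tau,\tau')\lesssim s$, we have $|P_sH|\lesssim L^{-d}$. Thus $|H-P_sH|\ge\mu^{-2}/2$ on $X$. By Lemma \ref{l:high}(a) and convexity,
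$$\|H-P_sH\|_2^2\lesssim L^2s\,\E_\sigma\|F_\sigma\|_4^4\le L^2s\,\E_\tau\|F_\tau\|_4^4\lesssim L^2s^{-n}|\T|.$$
The spectrum of $H$ lies in $B(0,Cr)$. So $X$ meets $O(\mu^4L^{n+2}|\T|)$ of the $r^{-1}$-cubes, and we conclude by \eqref{percube}.
\end{proof}

The next proposition is the heart of the paper. An extension estimate takes us from scale $1$ to a scale $r$ in one step, on each $r^{-1}$-cube. The obstacle to summing over cubes is that a tube at scale $r$ may meet many of them. We show that such tubes can be discarded as soon as $r/s$ is a large power of $\mu$.

\begin{proposition}\label{p:sparse}
For each $\epsilon>0$ there are a subfamily $\T'\subset\T$, with sum $H=F_{\T'}$, a scale $r\in[s,1]$ with $r/s\lesssim\mu^{C(\epsilon)}$, and sets $Z_\sigma\subset Z\subset X$ for $\sigma\in\D_r$, such that each $A_\sigma Z_\sigma$ is separated and
\begin{equation}\label{sparse}
\#X\lesssim\mu^{p+2\epsilon}\sum_{z\in Z}\big(\E_\sigma1_{Z_\sigma}(z)\widetilde H_\sigma^*(A_\sigma z)^q\big)^{p/q}.
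\end{equation}
\end{proposition}
\begin{proof}
Let $M=\mu^{C_0+n+1}$, $L\sim M\mu^2$ and $J=\lceil(p+1)/\epsilon\rceil$. If $sL^J>1$ we can take $r=1$, $\T'=\T$ and $Z_\sigma=Z=X$. So assume that $sL^J\le1$.

\emph{Step 1: removing the heavy tubes.} Let $\T'$ consist of the $T\in\T$ with $\#(X\cap2\mu T)\le M$. A point lies in $2\mu T$ for $O(\mu^n)$ tubes over each $\tau$, so $|\T\setminus\T'|\lesssim\mu^nM^{-1}\#X$. By Lemma \ref{l:crude}, $|F_{\T\setminus\T'}|\ge\frac1{2\mu}$ at only $O(\mu^{-1}\#X)$ points of $X$. Hence $|H|\ge\frac1{2\mu}$ on a set $X'\subset X$ with $\#X'\ge\#X/2$.

\emph{Step 2: choosing the scale.} Apply Lemma \ref{l:cluster} to $X'$ with $R_j=L^{j-J}/s$, using \eqref{percube}. We get $r\in[Ls,L^Js]$ and a family of $r^{-1}$-cubes, with mutual distances at least $L/r$, which contain $\gtrsim\mu^{-\epsilon}\#X$ points of $X'$. Form $Z$ by picking one point of $X'$ in each cube, and let
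$$Z_\sigma=\{z\in Z:|A_\sigma(z'-z)|\ge1\text{ for all }z'\in Z\setminus\{z\}\}.$$

\emph{Step 3: the discarded directions.} Fix $z\in Z$ and let $Q$ be its cube. We claim that
\begin{equation}\label{claim}
\big|\E_\sigma1_{Z\setminus Z_\sigma}(z)H_\sigma\big|\lesssim\mu^{-2}\quad\text{on }Q.
\end{equation}
Call $\tau\in\D_s$ \emph{active} if $z\in\mu T$ for some $T\in\T'$ over $\tau$. For the other $\tau$ we have $|H_\tau|\lesssim\mu^{-2}$ on $Q$. It thus suffices to show that the active $\tau$ lying in some $\sigma$ with $z\notin Z_\sigma$ form a proportion $O(\mu^{-2})$ of $\D_s$.

For such $\tau\subset\sigma$ pick $z'=z+(x',t')\in Z\setminus\{z\}$ with $|A_\sigma(x',t')|<1$. As $|z'-z|\ge L/r$, we have $L/r\lesssim|t'|\le r^{-2}$. Consider the ball
$$B_{z'}=B\Big(-\frac{x'}{t'},\frac L{r|t'|}\Big)\subset\R^d.$$
Its radius is between $Lr$ and $O(1)$, and $v_\tau$ lies in the concentric ball $\frac CLB_{z'}$. Let $\mathcal B$ be the family of balls so obtained, indexed by the points $z'$. They all lie in a ball of radius $O(1)$.

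If $v_{\tau'}\in B_{z'}$ for some $\tau'\in\D_s$, then $|A_{\tau'}(z'-z)|\le2$, because $L/r\le1/s$. By the definition of $\T'$, the point $v_{\tau'}$ therefore belongs to at most $M$ balls of $\mathcal B$ whenever $\tau'$ is active.

It follows that the balls $\frac14B$, $B\in\mathcal B$, have overlap at most $M$. Indeed, assume that several of them share a point. The smallest one contains $v_{\tau'}$ for an active $\tau'$, and this $v_{\tau'}$ lies in all the corresponding balls $B$. Consequently $\sum_{\mathcal B}|B|\lesssim M$. The balls $\frac CLB$ have radii at least $s$, so they contain a proportion $O(ML^{-d})=O(\mu^{-2})$ of the points $v_\tau$. This proves \eqref{claim}.

By \eqref{claim}, $|\E_\sigma1_{Z_\sigma}(z)H_\sigma|\ge\frac1{4\mu}$ on $X'\cap Q$. Apply Lemma \ref{l:local} to this sum, with exponents $q$ and $p+\epsilon$. Since $\widetilde H_\sigma^*\lesssim1$, summing over $Q$ gives \eqref{sparse}.
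\end{proof}

By Minkowski's inequality and \eqref{sample}, the sum in \eqref{sparse} is $\lesssim(\E_\sigma\|\widetilde H_\sigma\|_p^q)^{p/q}$. Apply $D(q,p)$ to each $\widetilde H_\sigma$. Its scale is $s/r\gtrsim\mu^{-C(\epsilon)}$, so the cost is $O(\mu^\epsilon)$. After renaming $\epsilon$ we obtain
\begin{equation}\label{large}
\#X\lesssim\mu^{p+\epsilon}\sup_{\T'\subset\T}[F_{\T'}]_{q,p}^p.
\end{equation}

\subsection{The proof of Theorems \ref{t1} and \ref{t3}}
Fix $p<p_1<p_2$. We first show that each sum with $[F]_{q,\infty}\le1$ satisfies
\begin{equation}\label{restricted}
|\{|F|>\alpha\}|\lesssim\alpha^{-p_1}[F]_{q,p}^p.
\end{equation}
We may assume $\alpha\le1$. Since $q\ge2$, the $\tau$ with $\|F_\tau\|_\infty>2/\alpha$ contribute at most $\alpha/2$ to $|F|$. The rest of $F$, multiplied by $\alpha$, is a packet sum. Now \eqref{restricted} follows from \eqref{large} with $\mu=2\alpha^{-2}$ and from \eqref{heights}.

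Next let $[F]_{q,p_2}=1$ and $b_\tau=\|\widetilde F_\tau\|_{p_2}$. Let $F^j$ collect the packets with $2^{-j-1}b_\tau<a_T\le2^{-j}b_\tau$. Let $N_{j,\tau}$ be the number of these over $\tau$, and put $N_j=\E_\tau b_\tau^qN_{j,\tau}$. By \eqref{heights} and Jensen's inequality,
$$\sum_j2^{-jp_2}N_j\lesssim1,\qquad[2^jF^j]_{q,\infty}\lesssim1,\qquad[2^jF^j]_{q,p}^p\lesssim N_j.$$
The terms with $2^j\alpha>C$ contribute at most $\alpha/2$ to $|F|$. To the others we apply \eqref{restricted}, testing $F^j$ at the level $c\alpha(2^j\alpha)^\gamma$, where $\gamma>0$ and $p_1(1+\gamma)<p_2$. This gives
$$|\{|F|>\alpha\}|\lesssim\sum_{2^j\alpha\le C}(2^j\alpha)^{-p_1(1+\gamma)}N_j.$$
Integration against $\alpha^{p_2-1}d\alpha$ yields $\|F\|_{p_2}^{p_2}\lesssim\sum_j2^{-jp_2}N_j\lesssim1$, which is \eqref{removal}. \qed

\section{The proof of Theorem \ref{t2}}\label{s:crit}

From now on the Hessian of $\phi$ is definite and $p=p_n=2+\frac4d$. Then $D(2,p)$ holds, so Section \ref{s:super} applies with $q=2$.

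\subsection{Two consequences of convexity}
The first is a version of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}. Related weighted forms are discussed in \cite{CLPY}. We include the short proof, which uses H\"older's inequality in the form
\begin{equation}\label{holder}
(\E b_\sigma^2)^{p/2}\le(\E g_\sigma)^{2/d}\,\E\big(b_\sigma^pg_\sigma^{-2/d}\big).
\end{equation}
Terms coming from empty families of tubes are omitted.

\begin{lemma}\label{l:RD}
If $F=F_\T$ is a packet sum at scale $s$ and $Y$ is separated, then
$$\sum_{y\in Y}F^*(y)^pG(y)^{-2/d}\lesssim\int|F|^pG^{-2/d}\lesssim s^{-\epsilon}|\T|.$$
\end{lemma}
\begin{proof}
The first inequality follows from \eqref{peetre} and \eqref{basic}. Fix a large $K$. If $s>K^{-2}$, the integral is $\lesssim\int G\lesssim_K|\T|$.

Otherwise let $Q$ be a $K^2$-cube with center $z_Q$. Apply $D(2,p)$ at scale $1/K$ to $\psi_QF$, and then \eqref{holder} with $g_\sigma=G_\sigma(z_Q)$. The functions $G$ and $G_\sigma$ vary slowly at scale $K^2$, as in \eqref{basic}. Hence
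$$\int_Q|F|^pG^{-2/d}\le C_\epsilon K^{\epsilon-d-2}\,\E_\sigma\int\psi_Q|F_\sigma|^pG_\sigma^{-2/d}.$$
Summing over $Q$ and changing variables, we find that
$$\int|F|^pG^{-2/d}\le C_\epsilon K^\epsilon\,\E_\sigma\int|\widetilde F_\sigma|^p\widetilde G_\sigma^{-2/d}.$$
Iterate, with $K$ so large that $C_\epsilon\le K^\epsilon$.
\end{proof}

\begin{corollary}\label{c:ref}
Let $F=F_\T$ be a packet sum and $\mu\ge1$. If $|F|\ge1/\mu$ and $G\le\kappa$ on a separated set $X$, then
$$\#X\lesssim\mu^{p+\epsilon}\kappa^{2/d}|\T|.$$
\end{corollary}
\begin{proof}
Apply \eqref{holder} to each term of \eqref{sparse}, with $g_\sigma=G_{\T'_\sigma}(A_\sigma z)$. Note that $\E g_\sigma\le\kappa$. Then sum over $z\in Z_\sigma$, using Lemma \ref{l:RD} for $\widetilde H_\sigma$. As before, the loss is an arbitrarily small power of $\mu$.
\end{proof}

The second consequence is an extension estimate beyond the Stein--Tomas exponent. In the smooth case such estimates go back to Bourgain \cite{B1}.

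\begin{lemma}\label{l:beyond}
There is $p_1<p$ such that $\|\Ex g\|_{p_1}\lesssim\|g\|_\infty$.
\end{lemma}
\begin{proof}
Let $\|g\|_\infty=1$, and let $|\Ex g|\ge1/\mu$ on a separated set $X$ of $N$ points, with $\mu$ large. We need $N\lesssim\mu^{p-c}$. Let $N(R)$ be the largest number of points of $X$ in an $R$-cube. We claim that for $0<b<1$
\begin{equation}\label{double}
N(R^2)\lesssim\mu^{p+\epsilon}b^{p-2}+b^{-C}N(R).
\end{equation}
If $Q$ is an $R^2$-cube, then $F=\psi_Q\Ex g$ is a sum at scale $1/R$ with $\|\widetilde F_\tau\|_2\lesssim1$. So $\sum a_T^2\lesssim1$ over each $\tau$. By \eqref{large} and \eqref{heights}, the packets with $a_T\le b$ contribute $\frac1{2\mu}$ or more at only $O(\mu^{p+\epsilon}b^{p-2})$ points of $X$.

The other packets form a family $\T$ with $O(b^{-2})$ tubes over each $\tau$. Let $\kappa=b^{pd/2}$. By Corollary \ref{c:ref}, they account for $O(\mu^{p+\epsilon}b^{p-2})$ points with $G_\T\le C\kappa$. By Lemma \ref{l:high}(b) with $L\sim Cb^{-2}/\kappa$, the set $\{G_\T>C\kappa\}$ meets $O(b^{-C})$ of the $R$-cubes. This proves \eqref{double}.

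Choosing for $b$ a small negative power of $\mu$, we see that a bound $N(R)\lesssim\mu^{p-\gamma}$ with $\gamma>0$ implies $N(R^2)\lesssim\mu^{p-\gamma'}$ with $\gamma'>0$. Start from $R\sim\mu^{1/n}$, where $N(R)\lesssim\mu$. After $O(1)$ steps we reach $R\ge\mu^{13}$ with $N(R)\lesssim\mu^{p-\gamma}$ for some $\gamma>0$.

Finally, $N/\mu\le\|\sum_{z\in X}c_ze(z\cdot\Phi)\|_{L^2([0,1]^d)}$ for some unimodular $c_z$. Square this and group the points into $R$-cubes. Use \eqref{decay} for nonadjacent cubes, and the dual of Lemma \ref{l:ext}, together with \eqref{sample}, for the other pairs. For each $p_2>p$ we get
$$\mu^{-2}N^2\lesssim N\cdot N(R)^{1-2/p_2}+R^{-1/6}N^2.$$
The last term can be absorbed. Since $2+(p-\gamma)(1-\frac2p)<p$, it remains to take $p_2$ close to $p$.
\end{proof}

\subsection{The bootstrapping argument}
Fix the constants $B_0,C_M$ and a scale $h_0$. Call a packet sum \emph{admissible} if it has these constants and its scale is at least $h_0$. Let $W$ be the least number such that
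$$\alpha^p|\{|F_\T|>\alpha\}|\le W|\T|$$
for all admissible packet sums, all phases and all $\alpha>0$. It is finite by the triangle inequality, and rescaling preserves admissibility. No constant below depends on $h_0$. We will prove that $W\lesssim1$.

We first show that values far above the square root cancellation level $(h^dG)^{1/2}$ rarely fill a horizontal ball.

\begin{lemma}\label{l:crowd}
There are $c>0$ and $\beta\in(0,\frac12)$ with the following property. Let $F=F_\T$ be admissible at scale $h$, let $1\le L\le1/h$ and let $\lambda>0$. Let $Y$ be the set of $k\in\Z^n$ such that $h^dG(k)\le cL^{-\beta}\lambda^2$, and such that $F^*>\lambda$ at more than $L^{d-\beta}$ of the $L$-neighbors of $k$. Then
$$\#Y\lesssim L^{-\beta}W\lambda^{-p}|\T|.$$
\end{lemma}
\begin{proof}
For $h\le\rho\le1$ and $\sigma\in\D_\rho$ put
$$u_\sigma=\rho^dF_\sigma\sum_{\dist(\sigma',\sigma)\le C\rho}\overline{F_{\sigma'}}.$$
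Then $u_\sigma$ has spectrum in $A_\sigma^tB(0,C')$, and the Fourier transforms of $|F|^2$ and $\E_\sigma u_\sigma$ agree on $|\zeta|\le2\rho$. Taking $\rho=h$ and using \eqref{basic}, we get
\begin{equation}\label{low}
\big|P_h|F|^2\big|\lesssim h^dG.
\end{equation}
Since $dp/2=d+2$, the definition of $W$ applied to the $\widetilde F_\sigma$ gives
$$\E_\sigma|\{|u_\sigma|>a\}|\lesssim Wa^{-p/2}|\T|,\qquad a>0.$$

Let $\widehat{K_\sigma}$ be a smooth bump adapted to $A_\sigma^tB(0,C')$ and equal to $1$ there. Consider the operator
$$(g_\sigma)\mapsto(P_\rho-P_{\rho/2})\E_\sigma(K_\sigma*g_\sigma)$$
acting on functions on $\D_\rho\times\R^n$, with normalized measure on $\D_\rho$. Its norm is $O(1)$ on $L^1$ and on $L^\infty$. It is $O(\rho^{1/2})$ on $L^2$, by Lemma \ref{l:high}(a). By interpolation, its norm on $L^{p/2,\infty}$ is bounded by a positive power of $\rho$. This space is normable, so we may sum over $h<\rho\le1/L$. For $V=(P_{1/L}-P_h)|F|^2$ and some $\gamma>0$ we obtain
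\begin{equation}\label{V}
\|V\|_{L^{p/2,\infty}}^{p/2}\lesssim L^{-\gamma}W|\T|.
\end{equation}

Let $w_1=\eta*(1+|\cdot|)^{-15n}$ and $\Omega(x,t)=L^{-d}w_1(x/L,t)$. Then $P_{1/L}\Omega=\Omega$ and $\|\Omega\|_1\lesssim1$. Also $G*\Omega\lesssim G$, because $L\le1/h$. Let $k\in Y$ and $|z-k|\le1$. Summing \eqref{peetre} over the $L$-neighbors $k'$ of $k$ and using \eqref{low}, we find that
$$L^{-\beta}\lambda^2\le L^{-d}\sum_{k'}F^*(k')^2\lesssim(|F|^2*\Omega)(z)\lesssim h^dG(k)+|V*\Omega(z)|.$$
If $c$ is small this forces $|V*\Omega(z)|\gtrsim L^{-\beta}\lambda^2$. By \eqref{V}, $\#Y\lesssim L^{\beta p/2-\gamma}W\lambda^{-p}|\T|$. Choose $\beta$ with $\beta(1+\frac p2)\le\gamma$.
\end{proof}

Here is the idea of the main inequality. We decompose at the scale $s$ where square root cancellation predicts $|F_\tau|\sim\alpha$. Packets of about this height are counted in $L^2$, and then Lemma \ref{l:crude} suffices. Packets of height $\mu\alpha$ are counted by $W$. If they are crowded, the previous lemma says that there are few of them. If they are not, we gain from one of the two consequences of convexity. The parameters $\kappa$ and $\ell$ are included for later use.

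\begin{proposition}\label{p:main}
Let $F=F_\T$ be admissible at scale $h$, and let $I$ be an interval of length $\ell h^{-2}$, $0<\ell\le\infty$. Assume that $|F|>\alpha$ and $G\le\kappa$ on a separated set $X\subset\R^d\times I$. Then for all large $\Lambda$
$$\alpha^p\#X\lesssim\Big(\Lambda^C\min(\kappa^{2/d},\ell+\alpha^{4/d})+\Lambda^{-c}W\Big)|\T|.$$
\end{proposition}
\begin{proof}
We may assume $\alpha\lesssim\kappa\lesssim1$. Put $\Delta=(\kappa/\alpha^2)^{1/d}\gtrsim1$, so that $\alpha^{p-2}\Delta^2=\kappa^{2/d}$. If $\Delta h\ge1$, the claim follows from \eqref{L2}.

Otherwise choose $s\in[h,1]$ with $s\sim\Delta h$. Regard $F$ as a sum at scale $s$, and decompose it into packets $F_U$, $U=(\tau,k)$, with heights $a_U=\widetilde F_\tau^*(k)$. Those with $a_U\le c\alpha$ contribute at most $\alpha/4$. So do, on $X$, those with $a_U\le\Lambda\alpha$ and $\dist(k_n,s^2I)>\Lambda$. Let $\U_0$ be the set of the remaining tubes with $a_U\le\Lambda\alpha$. By \eqref{L2} applied to each $\widetilde F_\tau$,
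$$|\U_0|\lesssim\alpha^{-2}\min(\Delta^2,\Lambda+\ell\Delta^2)|\T|.$$
By Lemma \ref{l:crude}, $|F_{\U_0}|\ge\alpha/4$ at only $O(\Lambda^{C_0}|\U_0|)$ points of $X$. This gives the first term.

For dyadic $\mu>\Lambda$ let $\U_\mu=\{U:\mu\alpha/2<a_U\le\mu\alpha\}$, where we take $\Lambda$ dyadic. The remaining points of $X$ are covered by the sets
$$X_\mu=\{z\in X:|F_{\U_\mu}(z)|\ge c_\epsilon\mu^{-\epsilon}\alpha\}.$$
By \eqref{sample} and the definition of $W$, applied to each $\widetilde F_\tau$,
$$|\U_\mu|\lesssim\Gamma:=W(\mu\alpha)^{-p}|\T|.$$
It suffices to prove that $\#X_\mu\lesssim\mu^{p-c}\Gamma$.

Let $p_1$ be as in Lemma \ref{l:beyond}, and let $L\sim\mu^{c_1}$ with $c_1=\min(\frac1{2d},\frac{p-p_1}4)$. We split $\U_\mu$ into three families:
\begin{itemize}
\item $\U^1$ consists of the tubes $(\tau,k)$ with $\widetilde G_\tau(k)>\mu\kappa$;
\item $\U^2$ consists of the other tubes having more than $L^{d-\beta}$ $L$-neighbors in $\U_\mu$;
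\item $\U^3$ consists of the rest.
\end{itemize}
At each point of $X_\mu$, one of the packet sums $(\mu\alpha)^{-1}F_{\U^i}$ has modulus $\gtrsim\mu^{-1-\epsilon}$. Let $X^i$ be the corresponding subset of $X_\mu$.

If $U=(\tau,k)\in\U^1$, then \eqref{basic} gives $w_U(z)\lesssim G_\tau(z)/(\mu\kappa)$. Also $\sum w_U^{1/2}\lesssim1$ over each $\tau$. So on $X$
$$G_{\U^1}\lesssim\E_\tau\big(G_\tau/(\mu\kappa)\big)^{1/2}\le\mu^{-1/2}.$$
By Corollary \ref{c:ref}, $\#X^1\lesssim\mu^{p-1/d+O(\epsilon)}\Gamma$.

If $(\tau,k)\in\U^2$, then $(\mu\alpha)^2\lesssim\widetilde G_\tau(k)^2\lesssim\mu\kappa$. Hence $\mu\lesssim\Delta^d$, and in particular $L\le s/h$. Moreover
$$(h/s)^d\widetilde G_\tau(k)\lesssim\mu\alpha^2,$$
which is much smaller than $L^{-\beta}(\mu\alpha)^2$. So Lemma \ref{l:crowd} applies to $\widetilde F_\tau$ with $\lambda=\mu\alpha/2$, and gives $|\U^2|\lesssim L^{-\beta}\Gamma$. By Corollary \ref{c:ref}, $\#X^2\lesssim\mu^{p+O(\epsilon)}L^{-\beta}\Gamma$.

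The same corollary shows that $X^3$ has $O(\mu^{p+O(\epsilon)}L^{-2\beta/d}\Gamma)$ points with $G_{\U^3}\le CL^{-\beta}$. By Lemma \ref{l:high}(b), its other points lie in $O(L^2\Gamma)$ of the $s^{-1}$-cubes. Each such cube contains $O(\mu^{(1+\epsilon)p_1})$ points of $X^3$, by Lemmas \ref{l:local} and \ref{l:beyond}.

Altogether
$$\#X_\mu\lesssim\mu^{p+O(\epsilon)}\big(\mu^{-1/d}+L^{-\beta}+L^{-2\beta/d}+L^2\mu^{p_1-p}\big)\Gamma,$$
and we finish by fixing a small enough $\epsilon$.
\end{proof}

Taking $\kappa\sim1$ and $\ell=\infty$ gives $W\le C\Lambda^C+C\Lambda^{-c}W$. For a large constant $\Lambda$ this implies $W\lesssim1$, uniformly in $h_0$. We insert this in Proposition \ref{p:main} and optimize $\Lambda$. For every packet sum, and $X$ as in the proposition, we get
\begin{equation}\label{RW}
\alpha^p\#X\lesssim\min(1,\kappa,\ell+\alpha)^c\,|\T|.
\end{equation}

\subsection{Packets of different heights}
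Estimate \eqref{RW} is of restricted type. To sum over heights without further logarithms, we show that it improves unless the level is nearly maximal or the tubes are very numerous.

\begin{proposition}\label{p:two}
There is $c_2>0$ such that for each packet sum $F_\T$ at scale $h$ and each $h^{-2}$-cube $Q$
$$\alpha^p|Q\cap\{|F_\T|>\alpha\}|\lesssim(\alpha+\varrho)^{c_2}|\T|,\qquad\text{where }\varrho=h^d|\T|.$$
\end{proposition}
\begin{proof}
By \eqref{RW} we may assume $\varrho<1$. Let $X$ be a separated subset of the set in question. Cut $Q$ into $K$ equal time slabs, and split $X$ into $X_1,\dots,X_K$ accordingly. Put $\nu_{T,j}=\sum_{z\in X_j}w_T(z)$, and let $j(T)$ maximize $\nu_{T,j}$. Let $\T_j$ consist of the tubes with $|j-j(T)|\ge2$.

If $z,z'$ lie in slabs whose indices differ by at least $2$, the points $A_\tau(z-z')$, $\tau\in\D_h$, are $\gtrsim1/K$ separated. Hence
$$\sum_Tw_T(z)w_T(z')\lesssim\sum_\tau w(A_\tau(z-z'))\lesssim K^d.$$
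By Cauchy--Schwarz,
$$\sum_j\sum_{z\in X_j}G_{\T_j}(z)\le h^d(K\#\T)^{1/2}\Big(\sum_j\sum_{T\in\T_j}\nu_{T,j}\nu_{T,j(T)}\Big)^{1/2}\lesssim K^{n/2}\varrho^{1/2}\#X.$$
After discarding at most half of $X$, we thus have $G_{\T_j}\lesssim K^{n/2}\varrho^{1/2}$ on each $X_j$.

On $X_j$, apply \eqref{RW} to $F_{\T_j}$ with this value of $\kappa$, and to $F_{\T\setminus\T_j}$ with $\ell=1/K$. Each tube lies in at most three of the sets $\T\setminus\T_j$. Therefore
$$\alpha^p\#X\lesssim\big(K(K^{n/2}\varrho^{1/2})^c+(K^{-1}+\alpha)^c\big)|\T|.$$
Let $K$ be comparable to a small negative power of $\varrho$.
\end{proof}

We can now prove that each sum $F$ at scale $h$ satisfies
\begin{equation}\label{weakF}
\|F\|_{L^{p,\infty}}\lesssim[F]_{p,p}.
\end{equation}
By \eqref{dict}, this gives \eqref{weak}. It suffices to prove \eqref{weakF} with the norm on the left taken over one $h^{-2}$-cube $Q$. Indeed, we may then apply it to $\psi_QF$ and use $\sum_Q[\psi_QF]_{p,p}^p\lesssim[F]_{p,p}^p$. Normalize so that $[F]_{p,p}^p=h^{-d}$, and decompose $F$ into packets.

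Group the tubes $T=(\tau,k)$ with $a_T\le1$ into families $\T^{(i)}$, $i\ge0$, according to $1+h^2\dist(A_\tau^{-1}k,Q)\sim2^i$. Then $|\T^{(i)}|\lesssim2^{in}h^{-d}$. Since $|A_\tau y|\gtrsim h^2|y|$, the functions $2^{in}\psi_QF_{\T^{(i)}}$ are packet sums, uniformly in $i$. By \eqref{RW} and the normability of $L^{p,\infty}$, all these packets contribute
$$\lesssim\sum_i2^{-in}(2^{in}h^{-d})^{1/p}\lesssim h^{-d/p}$$
to the $L^{p,\infty}(Q)$ norm.

For dyadic $a\ge2$ let $\T_a=\{T:a/2<a_T\le a\}$. By \eqref{heights}, $h^d|\T_a|\lesssim a^{-p}$. Fix $\alpha$ and put $\alpha_+=\max(\alpha,1)$. The families with $a\le c\alpha$ contribute at most $\alpha/2$. For the others we have $a\gtrsim\alpha_+$, and the levels $\alpha_a=c'\alpha(\alpha_+/a)^{c_2/(2p)}$ add up to at most $\alpha/2$. Proposition \ref{p:two}, applied to $a^{-1}F_{\T_a}$, gives
$$|Q\cap\{|F_{\T_a}|>\alpha_a\}|\lesssim\alpha_a^{-p}(\alpha_+/a)^{c_2}h^{-d}\lesssim\alpha^{-p}(\alpha_+/a)^{c_2/2}h^{-d}.$$
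Summing over $a$ completes the proof of \eqref{weakF}.

\medskip

It remains to deduce the strong type estimates. Given $\alpha$, we ignore the packets with $a_T\le c\alpha$. We use \eqref{weakF} for the others with $a_T\le\alpha h^{-d/2}$, and \eqref{L2} for the rest. By \eqref{heights},
$$|\{|F|>\alpha\}|\lesssim\alpha^{-p}h^d\sum_{c\alpha<a_T\le\alpha h^{-d/2}}a_T^p\ +\ \alpha^{-2}h^{d-2}\sum_{a_T>\alpha h^{-d/2}}a_T^2.$$
Integrate this against $\alpha^{p_0-1}d\alpha$, where $2<p_0\le p$. Recalling that $d(p-2)/2=2$, we obtain
$$\|F\|_p^p\lesssim\log(2/h)\,[F]_{p,p}^p,\qquad\|F\|_{p_0}^{p_0}\lesssim h^{\frac d2(p_0-p)}[F]_{p_0,p_0}^{p_0}\quad(p_0<p).$$
By \eqref{dict}, these are \eqref{strong} and \eqref{sub}. The exponent $2$ is covered by Plancherel's identity. Theorem \ref{t2} is proved. \qed

\section{Sharpness and the remaining cases}\label{s:last}

The powers of $\delta$ in Theorems \ref{t1} and \ref{t3} and in \eqref{weak} are attained by one wave packet in each direction, all centered at the origin. The power in \eqref{sub} is attained by packets that fill a ball of radius $\delta^{-1}$ in each direction, with random signs.

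The logarithm in \eqref{strong} comes from the major arcs, as in \cite{B2}. Take $Q(j)=\pm j_1^2\pm\dots\pm j_d^2$ and $a_j=1$ in Corollary \ref{cor}, with $N$ large. Let $q\le N^{1/2}$ be odd, let $(a,q)=1$ and let $b\in\Z^d$. The evaluation of Gauss sums shows that $|u(x,t)|\gtrsim N^dq^{-d/2}$ when $|x-b/q|\le c/N$ and $|t-a/q|\le c/N^2$. These regions are disjoint. With $\varphi$ denoting Euler's function,
$$\int_{[0,1]^n}|u|^{p_n}\gtrsim\sum_{q\le N^{1/2},\ q\text{ odd}}\varphi(q)q^dN^{-d-2}(N^dq^{-d/2})^{p_n}\sim N^{d+2}\log N.$$
Thus \eqref{strong} is sharp for the elliptic paraboloid, whose $l^p$ decoupling constant is now determined up to a constant factor for all $n\ge2$ and $2\le p<\infty$. The example also shows that Theorem \ref{t1} fails at $p=p_n$ for paraboloids of every signature.

It is natural to expect that Theorem \ref{t2} holds without convexity. Our proof does not give this, because Lemma \ref{l:RD} fails for surfaces containing lines. On the saddle in $\R^3$, take the $s^{-1}$ caps along a line, and over each of them $s^{-1}$ tubes filling a common slab. Then $|\T|\sim1$, while one can arrange that $|F|\sim G\sim s$ on a $1\times s^{-2}\times s^{-2}$ box. Hence $\int|F|^4G^{-1}\gtrsim s^{-1}$. For hyperbolic paraboloids, we can only say that the loss at $p_n$ lies between $(\log\frac1\delta)^{1/p_n}$ and $\delta^{-\epsilon}$.

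\end{document}
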